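# Optimal Reordering of Vector Sums in Lebesgue Spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** In the Steinitz problem, vectors $v_1,\dots,v_T\in\mathbb R^n$ with sum zero must be ordered so that every prefix sum is small. We determine the best bound, up to constants, when the vectors have $\ell_p$-norm at most one and the prefix sums are measured in $\ell_q$. For $2\le p\le q\le\infty$ with $(p,q)\ne(2,\infty)$, it is $\Theta_{p,q}(n^{1/2-1/p+1/q})$, with no dependence on $T$.

In particular, for every $p>2$ all coordinates of all prefix sums can be kept below $O_p(n^{1/2-1/p})$. The best earlier bound independent of $T$ was $O(n^{1-1/p})$. At the excluded endpoint, which is the Komlós setting, we obtain $O(\log^2 n)$. The case $p=q$ gives the conjectured bound $O(\sqrt n)$, uniformly for $2\le p\le\infty$.

The proof builds the order from coarse time scales to fine ones. It rounds at each scale using the recently proved Komlós conjecture, and a potential function shows that the total cost depends only on the dimension.

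## 1 Introduction

Let $\mathsf{St}_{p,q}(n)$ be the smallest $B$ with the following property. Every finite family $v_1,\dots,v_T\in\mathbb R^n$ with $\|v_i\|_p\le1$ and $\sum_i v_i=0$ has an order $\pi$ such that
$$\max_{t\le T}\|v_{\pi(1)}+\dots+v_{\pi(t)}\|_q\le B .$$
This is the version of prefix discrepancy in which one controls the order of arrival. As in the signed versions, the central question is whether controlling all prefixes of a long sequence costs more than controlling a single sum.

**Prescribed order.** Suppose first that the order is given and we choose signs. For i.i.d. arrivals, Bansal, Jiang, Meka, Singla and Sinha [BJMSS21] matched the offline bounds online, up to $\mathrm{polylog}(nT)$ factors. Alweiss, Liu and Sawhney [ALS21] handled oblivious adversaries. For Euclidean unit vectors, the optimal online bound against such adversaries is $\Theta(\sqrt{\log T})$ [KRR24, Ade26]. For vectors in the cube, $O(\sqrt n)$ is possible when $T\le\exp(n/\mathrm{polylog}\,n)$ [AT26].

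Offline, Guo, Fang and Lu [GFL26] proved the Komlós conjecture, which concerns only the final sum. Kintali [Kin26] showed that its prefix version is false.

**Free order.** Steinitz [Ste13] proved that reordering removes the dependence on $T$. Grinberg and Sevastyanov [GS80] obtained the bound $n$ for every norm. The bound $O(\sqrt n)$ has long been conjectured for $\ell_2$ and $\ell_\infty$; see [Bár08]. Banaszczyk [Ban12] reached it up to terms that grow with $T$, and Dutta, Jha and Jiang [DJJ26] gave constructive bounds of that kind.

A recent preprint [Ope26] settles the Euclidean case, even for signs in a prescribed order. Comparing norms, it gives $\mathsf{St}_{p,q}(n)=O(n^{1-1/p})$ for $2\le p\le q$. For a single signed sum, however, Reis and Rothvoss [RR23] showed that the right exponent is $1/2-1/p+1/q$. When $q=\infty$ the two bounds differ by a factor $\sqrt n$.

### 1.1 Our Results

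We show that a suitable order keeps every prefix at the scale of a single signed sum.

**Theorem 1.1 (Reordering in Lebesgue spaces).** *There are absolute constants $c,C>0$ with the following property. If $2\le p\le q\le\infty$ and $\epsilon:=\frac12-\frac1p+\frac1q>0$, then*
$$c\,n^{\epsilon}\le \mathsf{St}_{p,q}(n)\le C\epsilon^{-2}n^{\epsilon}.$$

**Corollary 1.2.** *Every zero-sum family in $\mathbb R^n$ can be ordered so that its prefix sums obey the following bounds.*

(a) *If $\|v_i\|_p\le1$ with $p>2$, their $\ell_\infty$-norm is $O_p(n^{1/2-1/p})$.*

(b) *If the $v_i\in[-1,1]^n$ are $s$-sparse, their $\ell_\infty$-norm is $O(\sqrt s\log^2(2n/s))$.*

(c) *If $\|v_i\|_2\le1$, their $\ell_\infty$-norm is $O(\log^2(2n))$.*

(d) *If $\|v_i\|_p\le 1$ with $2\le p\le\infty$, their $\ell_p$-norm is $O(\sqrt n)$.*

For (a)–(c), take $q=\infty$. In (b) choose $p$ so that $\epsilon=1/(2+\log(n/s))$, and in (c) so that $\epsilon=1/(2+\log n)$. For (d), take $q=p$. Subtracting the mean gives the same bounds in (a), (c) and (d) for families with nonzero sum, with prefixes measured against the straight line to the total.

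We do not decide whether $\mathsf{St}_{2,\infty}(n)$ is bounded. Our proof also uses the freedom of order in an essential way, so it does not settle the problem of signs in a prescribed order.

### 1.2 High-Level Approach

Some directions occur in most vectors and others in very few, so different directions evolve on different time scales. The covariance decomposition of [BJMSS21] separates these scales and pays for their number. We cannot afford this, since there may be as many relevant scales as dimensions.

We let the fine scales correct the coarse ones. A rounding error is first reduced using vectors that are still abundant. What remains lies mostly in directions that are becoming scarce at the current scale, and each direction passes through that stage essentially once. The reduction is a regularized projection, as in the Gram–Schmidt walk [BDGL18, HSSZ24]. We compute it in a norm that gives extra weight to coordinates that have ever been large. These weights only increase, so the costs telescope coordinate by coordinate.

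## 2 Proof Overview

**Blocks.** At level $k$ the vectors are divided among $2^k$ cyclically ordered blocks. We cut each block at one quarter and three quarters, and erase the old boundaries. This is Chaikin's corner-cutting rule [Cha74]. Each new prefix sum is a convex combination of two old ones plus a rounding error, so a convex potential only has to pay for the errors. Section 4 shows that the blocks remain representative samples of the family.

**Reservoirs.** We allow a prefix sum to carry a small fractional correction on vectors of the adjacent block. The correction is folded into the next rounding. Section 5 bounds the part of an error that such corrections cannot absorb. The Komlós theorem keeps every coefficient of the correction small, with no logarithmic loss.

**Pins.** An isolated vector always belongs to some block, and rounding it at every level would be too expensive. We therefore *pin* it: from then on it moves in a fixed direction, fast enough to affect any given prefix at only four levels. The potential is evaluated at a slightly displaced point that anticipates these moves. Section 6 gives the construction and the drift analysis.

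## 3 Preliminaries

### 3.1 Notation

We write $|\cdot|$ for the Euclidean norm and $\|\cdot\|_F$ for the Frobenius norm. Powers of a vector are taken coordinatewise, and vectors also act as diagonal matrices. Put
$$\nu=1-2/p,\qquad a=2\nu+2-2\epsilon=2-4/q+2\epsilon\in[1,4].$$

We choose, in this order, a small constant $c_0$, a large constant $K$, a small constant $\kappa$, and finally $\eta=c_1\epsilon^2$ with $c_1$ small. The symbols $\lesssim$ and $O(\cdot)$ hide absolute constants independent of $K,\kappa,\eta$. The symbols $\lesssim_*$ and $O_*(\cdot)$ also allow dependence on $K$ and $\kappa$.

Discard zero vectors and set $u_i=\sqrt\eta\,v_i/(2n^{\nu/2})$. A *weight* is a vector $S\in[1,\infty)^n$ with $|S|^2\le4n$. Given a weight, define, for a vector $h$ and a matrix $M$,
$$\hat h=\eta^{-1/2}S^\nu h,\qquad \hat M=\eta^{-1}S^\nu MS^\nu,\qquad \|h\|_S^2=\sum_rS_r^ah_r^2=\eta|S^{1-\epsilon}\hat h|^2 .$$
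Hölder's inequality gives $|\hat u_i|\le1$ for every weight.

### 3.2 Lewis Weights

We use the $\ell_4$ Lewis weights [Lew78]. Work in the span of the $u_i$, of dimension $n'\le n$. Maximize $\log\det\sum_ib_iu_iu_i^\top$ over $b\ge0$ with $|b|^2=n'$, and put $\ell_i=b_i^2$. The optimality conditions give
$$W=\sum_i\ell_i^{1/2}u_iu_i^\top,\qquad u_i^\top W^{-1}u_i=\ell_i^{1/2},\qquad 0<\ell_i\le1,\qquad\sum_i\ell_i\le n .$$
Number the vectors so that $\ell_1\ge\ell_2\ge\cdots$. At level $k\ge0$, write
$$x_i=2^k\ell_i,\quad \omega_i=x_i^{1/4}\mathbf 1[x_i\le2],\quad N_k=2^{-k/2}W,\quad s_k=\sum_i\ell_i\min(x_i,1/x_i)^{1/4}.$$
Then
$$u_iu_i^\top\preceq x_i^{1/2}N_k,\qquad \sum_ks_k\lesssim n,\qquad s_{k'}\le2^{|k-k'|/4}s_k .$$
The matrices $\phi_i=\ell_i^{1/2}W^{-1/2}u_iu_i^\top W^{-1/2}$ sum to $I$ and satisfy $\|\phi_i\|_F=\ell_i$. Let $V_j=\{i:2^{-j-1}<\ell_i\le2^{-j}\}$.

### 3.3 Rounding

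**Theorem 3.1 ([GFL26]; see also [KL26]).** *Any finite family of vectors of Euclidean norm at most one has a signed sum of $\ell_\infty$-norm at most $3\sqrt{2\pi}$.*

**Lemma 3.2.** *For $i$ in a set $X$, let $\alpha_i\in[0,1]$, $b_i\in\mathbb R$, and let $a_i$ be vectors with $|a_i|\le1$. There is $\chi\in\{0,1\}^X$ such that $\delta=\chi-\alpha$ satisfies:*

(a) $\|\sum_i\delta_ia_i\|_\infty\lesssim1$;

(b) $\sum_i\delta_iF(\ell_i)\le\max_{i\in X}F(\ell_i)$ *for every nondecreasing $F\ge0$;*

(c) $\sum_i\delta_ib_i\le0$.

*Proof.* By compactness, assume $\alpha$ is dyadic. Remove its binary digits from the last to the first, as in [LSV86]. At digit $j$, pair consecutive indices whose digit is one. Give opposite signs to the members of each pair, applying Theorem 3.1 to the differences and the possible leftover vector.

Every initial segment of these signs has sum at most one in absolute value, so summation by parts gives (b). Reverse all signs if needed for (c), and add $2^{-j}$ times the signs to $\alpha$. Summing over $j$ proves the lemma. ∎

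Part (a) also gives Euclidean bounds. If $h_ih_i^\top\preceq\Sigma$ for all $i$, and $L$ is linear, we may require
$$\Big|L\sum_i\delta_ih_i\Big|\lesssim\|L\Sigma^{1/2}\|_F. \tag{1}$$
To see this, take $a_i=\Sigma^{-1/2}h_i$, written in an eigenbasis of $\Sigma^{1/2}L^\top L\Sigma^{1/2}$, with inverses taken on the range. By concatenation we may impose many requirements at once, provided each index occurs in $O(1)$ of them.

### 3.4 Matrix Inequalities

The function $f(M)=M(I+M)^{-1}$ is operator monotone on positive semidefinite matrices. We use two facts.

**(M1)** If $M\preceq M'+E_1+E_2$, all four being positive semidefinite, then $f(M)\preceq f(M')+E$ with $0\preceq E\preceq I$ and $\operatorname{tr}E\le\operatorname{tr}E_1+\operatorname{rank}E_2$. Indeed, take $E=f(M'+E_1+E_2)-f(M')$.

**(M2)** If $-M\preceq H\preceq M$ and $P$ is an orthogonal projection, then $\|PH\|_F^2\le\|M\|_{\rm op}\operatorname{tr}(PM)$. Indeed, $H=M^{1/2}H'M^{1/2}$ with $\|H'\|_{\rm op}\le1$.

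## 4 Subdivision into Representative Blocks

The *block* $(k,b)$, for $b\in\mathbb Z$, is the interval of length $2^{-k}$ centered at $b2^{-k}$. Its *children* are $(k+1,2b-1)$, $(k+1,2b)$ and $(k+1,2b+1)$. Even blocks have one parent and odd blocks have two.

The *cone* of a block consists of that block and its ancestors. If the block has center $t$, the level-$k$ members of its cone have centers at distance less than $2^{-k}$ from $t$. There are at most two of them.

Initially each level-$0$ block holds its own copy of the family, and all vectors are *free*. We make all choices for one unit of time and repeat them periodically. Thus any $2^k$ consecutive level-$k$ blocks hold each vector exactly once. Let $X(B)$ be the set of free vectors in $B$.

### 4.1 Pins

When $B=(k,b)$ is processed, the first 16 vectors of $X(B)$ become *pins* (all of them, if there are fewer). Each receives a direction $\sigma\in\{\pm1\}$, specified in Section 6, and moves to block $(k+1,2b+4\sigma)$. At each later level it moves from $(k',b')$ to $(k'+1,2b'+3\sigma)$.

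The first move *hits* the level-$k$ blocks $b$, $b+\sigma$ and $b+2\sigma$. A later move hits the level-$k'$ blocks $b'$ and $b'+\sigma$. The pin converges to the point $(2b+7\sigma)2^{-k-1}$, its *limit*.

**Lemma 4.1.** *For each $t$ and $k$, only $O(1)$ pins created at levels at most $k$ have limits within $5\cdot2^{-k}$ of $t$. If a pin hits a level-$k$ member of the cone of a block centered at $t$, its limit is within $5\cdot2^{-k}$ of $t$. Each pin hits a given cone at no more than four levels.*

*Proof.* A pin created at level $k_0$ has as its limit an odd multiple of $2^{-k_0-1}$. So each point is the limit of at most 32 pins, which gives the first claim.

The center of a block hit at level $k$ is at distance between $1.5\cdot 2^{-k}$ and $3.5\cdot2^{-k}$ from the limit. If that block is in the cone, the distance from $t$ to the limit lies in $(0.5\cdot 2^{-k},\,4.5\cdot2^{-k})$. This holds for at most four values of $k$. ∎

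In particular, each block contains $O(1)$ pins and is hit by $O(1)$ pins.

### 4.2 Halving the Free Vectors

The remaining vectors of $X(B)$ are halved into $X_1$ and $X_2$. Each of these is halved into an *early* and a *late* set, and each of those is halved again. Thus $X_1$ and $X_2$ each have four ordered *pieces*. The first pieces go to the left child, the second and third to the middle child, and the fourth to the right child.

A *halving* of $X$ applies Lemma 3.2 with
$$|\alpha_i-\tfrac12|\le c_0\omega_i \tag{2}$$
and splits $X$ according to $\chi$.

Every free vector has a multiplier $m_i$, initially one. A halving divides it by $2\alpha_i$ if $\chi_i=1$, and by $2(1-\alpha_i)$ otherwise. The sum of $\omega_i$ over all levels is $O(1)$, so $m_i\in[1/2,2]$ when $c_0$ is small. In each halving we also require, for every $j\ge k$, that
$$\Big\|\sum_{i\in X\cap V_j}\frac{\delta_im_i}{\alpha_i}\phi_i\Big\|_F+\Big\|\sum_{i\in X\cap V_j}\frac{\delta_im_i}{1-\alpha_i}\phi_i\Big\|_F\lesssim\Big(\sum_{i\in X\cap V_j}\ell_i^2\Big)^{1/2}. \tag{3}$$
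These are instances of (1) with $\Sigma=\sum h_ih_i^\top$, and each index occurs in at most two of them.

**Lemma 4.2 (Counts).** *For every level-$k$ block $B$ and every $0<y\le1$,*
$$\sum_{i\in X(B):\,x_i>1}x_i^{1/2}\lesssim s_k,\qquad\sum_{i\in X(B)}\min(x_i,y)^2\lesssim y^{3/4}s_k .$$
*For sufficiently large $k$, no free vectors remain.*

*Proof.* Let $F\ge0$ be nondecreasing, and put $\mu(\ell)=1+4c_0\min(2^k\ell,1)^{1/4}$. Both $\alpha_i$ and $1-\alpha_i$ are at most $\mu(\ell_i)/2$. Apply Lemma 3.2(b) twice. The sum of $F$ over two corresponding pieces of $X_1$ and $X_2$ is at most
$$\frac14\sum_{X_1\cup X_2}\mu^2F+4\max_{X_1\cup X_2}\mu^2F\le\frac14\sum_{X(B)}\mu^2F .$$
The inequality holds because the 16 largest terms were pinned.

Every new block receives two such pairs of pieces. For small $c_0$, induction on $k$ therefore gives
$$\sum_{i\in X(B)}F(\ell_i)\lesssim2^{-k}\sum_{i=1}^TF(\ell_i)\max(1,x_i)^{1/8}.$$
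Since $2^{-k}=\ell_i/x_i$, both estimates follow by comparing terms with those of $s_k$. Taking $F=1$ gives $|X(B)|<1$ for large $k$. ∎

### 4.3 Reservoirs

Take $X_2$ or a piece of $X_1$. Delete its first 16 vectors and all vectors with $x_i>1$. The result is a *reservoir* $Y$, with matrix
$$C_Y=\kappa^2\sum_{i\in Y}x_i^{1/2}u_iu_i^\top .$$
A reservoir made from a piece passes to a child of $B$, keeping the same matrix. None of its vectors is pinned in that child. The *reservoirs of a block* are those it creates and those it receives from its parents.

**Lemma 4.3.** *There is $t_0=t_0(\kappa)$ such that, for every reservoir $Y$ of a level-$k$ block, every weight $S$ and every $t\ge t_0$,*
$$f(\hat N_k/t)-E\preceq f(\hat C_Y)\preceq f(t\hat N_k)+E$$
*for some $0\preceq E\preceq2I$ with $\operatorname{tr}E\lesssim s_kt^{-1/2}$.*

*Proof.* Assign density $2^{-k}$ to $X(B)$, and halve the density at each halving. For a set $X$ of density $d$, define
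$$\mathrm{dev}_j(X)=d^{-1}\sum_{i\in X\cap V_j}m_i\phi_i-\sum_{i\in V_j}\phi_i .$$
The deviation of a new block is the average of the deviations of its four pieces.

Let $j\ge k\ge k'$. By (3) and Lemma 4.2, a halving at level $k'$ changes $\mathrm{dev}_j$ by
$$O\big(2^{3(k'-j)/8}\sqrt{s_{k'}}\big)\le O\big(2^{3(k-j)/8}2^{-(k-k')/4}\sqrt{s_k}\big)$$
in Frobenius norm. So does deleting 16 vectors. Sum over $k'$ and then over $j$. For a reservoir created at level $k$ and each dyadic $y\le1$, we obtain
$$d^{-1}\sum_{i\in Y:\,x_i\le y}m_i\phi_i=I-\sum_{i:\,x_i>y}\phi_i+Z_y,\qquad\|Z_y\|_F^2\lesssim y^{3/4}s_k. \tag{4}$$
Here $2^kd\in[1/8,1]$, and $N_k^{-1/2}C_YN_k^{-1/2}=\kappa^22^k\sum_{i\in Y}\phi_i$.

Take $y=1$ and count the large eigenvalues of $Z_1$. This gives $C_Y\preceq tN_k+E_2$, where $E_2\succeq0$ has rank $O(s_k/t^2)$.

For the other direction, $Z_y$ has $O(y^{3/4}s_k)$ eigenvalues below $-1/2$. Hence (4) gives
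$$N_k\preceq\frac{32}{\kappa^2}C_Y+E_1+E_2',\qquad E_1=2^{1-k}\sum_{i:\,x_i>y}x_i^{1/2}u_iu_i^\top,$$
where $E_2'\succeq0$ has rank $O(y^{3/4}s_k)$. Since $|\hat u_i|\le1$, we have $\operatorname{tr}\hat E_1\le2y^{-3/4}s_k$. Divide by $t\ge32/\kappa^2$, choose $y\asymp t^{-2/3}$, and apply (M1) to both inequalities.

Passing to the next level changes $N_k$ and $s_k$ by constant factors, which covers inherited reservoirs. ∎

## 5 Absorbing Errors

For a reservoir $Y$, a weight $S$ and a vector $e$, define the *residual*
$$w(e;Y,S)=e-\sum_{i\in Y}\gamma_i(e)u_i,\qquad\gamma_i(e)=\kappa^2x_i^{1/2}\hat u_i^\top(I+\hat C_Y)^{-1}\hat e .$$
Here $x_i$ refers to the level at which $Y$ was created. The residual is linear in $e$, and
$$\hat w=(I-f(\hat C_Y))\hat e,\qquad|\hat w|\le|\hat e|,\qquad\sum_{i\in Y}\big(\gamma_i(e)/\kappa\omega_i\big)^2\le|\hat e|^2. \tag{5}$$

Let $\beta(\mu)=\min(\mu,1/\mu)^{\epsilon/6}$, with $\beta(0)=0$. For $k'\le k$, define
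$$\theta(k',k;S)=\sum_{j=k'}^k\Big(s_j+\operatorname{tr}\big(S^{2-\epsilon}\beta(\hat N_j)\big)\Big).$$
For weights $S^-\le S$, define
$$L_r(N,S)=\big[(I+\hat N)^{-1}\big]_{rr}+4\nu\log S_r,\qquad\vartheta(k;S^-,S)=\sum_rS_r^{2-\epsilon}\big(L_r(N_k,S)-L_r(N_k,S^-)\big).$$

**Lemma 5.1 (Residuals).** *The function $L_r$ is nonincreasing in $N$ and nondecreasing in $S$. Moreover, let $Y,Y'$ be reservoirs of a level-$k$ block, and let $u$ be any of the $u_i$.*

(a) $\|w(u;Y,S)-w(u;Y',S)\|_S^2\lesssim_*\eta\,\theta(k,k;S)$.

(b) *Let $B_0$ be a block of level $k_0\le k+5$, and put $k'=\min(k_0,k)$. There is a matrix $\Sigma$ with $\hat u_i\hat u_i^\top\preceq\Sigma$ for all $i\in X(B_0)$, and*
$$\|S^{1-\epsilon}(I-f(\hat C_Y))\Sigma^{1/2}\|_F^2\lesssim_*\theta(k',k;S).$$
*In particular, $\|w(u_i;Y,S)\|_S^2\lesssim_*\eta\,\theta(k',k;S)$ for these $i$.*

(c) *If $S^-\le S\le2S^-$, then*
$$\|w(u;Y,S)-w(u;Y,S^-)\|_S^2\lesssim_*\eta\big(\theta(k,k;S)+\vartheta(k;S^-,S)\big).$$

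*Proof.* Write $F=f(\hat C_Y)$, $J=\sum_{j=k'}^k\beta(\hat N_j)$ and $s=\sum_{j=k'}^ks_j$, taking $k'=k$ in (a). Let $t\ge t_0$ and $G=f(2t\hat N_{k'})$. Checking each eigenvalue shows that
$$G-f(\hat N_k/t)\preceq O(t^{\epsilon/6})J,\qquad(I-G)^2G\preceq O(t^{\epsilon/6})J. \tag{6}$$
For the first inequality, an eigenvalue either passes within a factor $\sqrt2$ of one between levels $k'$ and $k$, or stays on one side of one. In the latter case use $f(\mu)\le\min(1,\mu)$ or $1-f(\mu)\le\min(1,1/\mu)$.

Lemma 4.3 and (M2) now show that, for $H=F-f(\hat N_k)$ or $H=G-F$, and any coordinate projection $P$,
$$\|PH\|_F^2\lesssim t^{\epsilon/6}\operatorname{tr}(PJ)+st^{-1/2}. \tag{7}$$
Let $P_j$ project onto the coordinates with $2^j\le S_r<2^{j+1}$. Apply (7) to $P_j$ with $t=t_02^{6j}$, multiply by $2^{(2-2\epsilon)j}$, and sum over $j$. This gives
$$\|S^{1-\epsilon}(F-f(\hat N_k))\|_F^2\lesssim_*\theta(k,k;S), \tag{8}$$
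which implies (a).

For (b), put
$$M=N_{k_0}+\sum_{i\in X(B_0):\,2^{k_0}\ell_i>1}u_iu_i^\top,\qquad\Sigma=2f(\hat M).$$
Every $i\in X(B_0)$ satisfies $u_iu_i^\top\preceq M$ and $|\hat u_i|\le1$. Since $f(\hat M)^{-1}=\hat M^{-1}+I$ on the range, we get $\hat u_i\hat u_i^\top\preceq\Sigma$.

By Lemma 4.2, $\operatorname{tr}(N_{k_0}^{-1}(M-N_{k_0}))\lesssim s$. So $M$ is at most $2tN_{k'}$ plus a positive semidefinite matrix of rank $O(s/t)$. By (M1) and (6), the quantity $\|P(I-G)\Sigma^{1/2}\|_F^2$ also obeys the bound in (7). Write $I-F=(I-G)+(G-F)$ and sum over the $P_j$ as before. This proves (b).

Next let $S^-\le S$. Put $\Lambda=I-(S^-/S)^{2\nu}$ and $E=\Lambda(I-\Lambda)^{-1}$. Let $Q$ and $Q^-$ denote $(I+\hat N)^{-1}$ for the weights $S$ and $S^-$. Then $(1-\Lambda_{rr})Q^-_{rr}=[(Q^{-1}+E)^{-1}]_{rr}$. The Woodbury identity and $Q\preceq I$ give
$$(Q^{-1}+E)^{-1}=Q-QE^{1/2}(I+E^{1/2}QE^{1/2})^{-1}E^{1/2}Q\preceq Q-Q\Lambda Q .$$
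Since $\Lambda_{rr}\le2\nu\log(S_r/S_r^-)$, it follows that
$$L_r(N,S)-L_r(N,S^-)\ge(Q\Lambda Q)_{rr}+\Lambda_{rr}\ge0. \tag{9}$$
Monotonicity in $N$ is immediate.

Finally, the resolvent identity shows that the difference in (c), in the hat coordinates of $S$, equals $-F\Lambda\hat w^-$. Here $w^-=w(u;Y,S^-)$, so $|\hat w^-|\le2$. Take $N=N_k$, write $F=(F-f(\hat N_k))+I-Q$, and apply (8) and (9). ∎

## 6 Constructing the Order

### 6.1 Potential Function and Algorithm

**The potential.** Let $\psi$ solve $\psi''=\psi^{a-1}$ with $\psi(0)=1$ and $\psi'(0)=0$. Set it to $+\infty$ outside its maximal interval of existence. It is even and convex, and $(\psi')^2=\frac2a(\psi^a-1)$. Since $a/2=1-2/q+\epsilon$, integration gives
$$|y|\lesssim\epsilon^{-1}\psi(y)^{2/q}. \tag{10}$$
Define
$$H(x,s)=\min_{s'\ge s}\big(s'^2+(x-s')_+^2\big),\qquad\Phi(y,S)=\sum_{r=1}^nH(\psi(y_r),S_r).$$
The function $H$ equals $s^2+(x-s)_+^2$ for $x\le2s$, and $x^2/2$ for $x\ge2s$. It is jointly convex, nondecreasing in $x$, and has Lipschitz gradient. So $\Phi$ is convex and $\Phi(y,S)\ge|S|^2$.

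**States.** Suppose coefficients $\xi_i$ are assigned to all copies of the vectors, equal to one far to the left and zero far to the right. Their *position* is
$$\sum_i\big(\xi_i-\mathbf 1[i\text{ started in a block }(0,b)\text{ with }b<0]\big)u_i .$$
Shifting by one period does not change the position, because the family sums to zero.

Each block $B$ has a left and a right *state*, $z^L$ and $z^R$, of the form $(y,S)$ with $\psi(y_r)\le3S_r$. The vector $y$ is the position of the following coefficients. Vectors in blocks to the left of that endpoint have coefficient one, and all others have coefficient zero. To these we add a *correction* $c$, supported on an inherited reservoir of $B$, with $|c_i|\le C_1\kappa\omega_i$ for an absolute constant $C_1$.

At level $0$, all corrections vanish and all states are $(0,\mathbf 1)$, with potential $n$. Put $\bar z_B=(z^L+z^R)/2$ and $\Delta_B=z^R-z^L$.

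We process a level-$k$ block $B$ in five steps.

**Step 1: weights and pins.** Let $S_B$ be the coordinatewise maximum of the $S$-parts of its two states and of all $S_{B^-}$, where $B^-$ has level $k-1$ and center within $2^{2-k}$ of the center of $B$. We will check that $S_B$ is a weight. Hats now refer to $S_B$, and
$$\|(y,S)\|_B^2:=\|y\|_{S_B}^2+|S|^2 .$$
We identify a vector $h\in\mathbb R^n$ with $(h,0)$.

Create the pins, and halve the other free vectors into $X_1,X_2$ with $\alpha_i=1/2$. Let $Y_B$ be the reservoir made from $X_2$, and write $w_B(e)=w(e;Y_B,S_B)$.

If $k<5$, every new pin has direction $+1$. Otherwise let $A$ be a level-$(k-5)$ block whose center is nearest to that of $B$. A new pin $u$ receives a direction $\sigma$ with $\sigma\langle g_A,w_A(u)\rangle\ge0$, where $g_A$ is defined in Step 2. We call $A$ its *deciding block*, and write $\tilde u=-\sigma u$.

**Step 2: the gradient.** Let $\mathcal P(B)$ be the set of pins created before level $k$ that hit $B$ or one of its descendants. For $u\in\mathcal P(B)$, let $r_B(u)$ be the largest number of blocks that it hits on a descending chain starting at $B$. By Lemma 4.1, $|\mathcal P(B)|=O(1)$ and $r_B(u)\le4$. Put
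$$p_B(u)=K\max\big\{\|w_A(u)\|_A^2:\ A\text{ in the cone of }B,\ u\in\mathcal P(A)\big\}.$$
Choose numbers $\lambda_u\in[0,r_B(u)]$ that maximize
$$\Phi\Big(\bar z_B+\sum_u\lambda_uw_B(\tilde u)\Big)-\sum_up_B(u)\lambda_u^2. \tag{11}$$
Let $\zeta_B$ be the resulting argument of $\Phi$, and set $g_B=\nabla_y\Phi(\zeta_B)$.

**Step 3: the bias.** Write $Uc=\sum_ic_iu_i$. Let $C_2$ be a large absolute constant and $C_\kappa$ a large constant depending on $\kappa$. Put
$$\rho_B^2=C_\kappa\eta\Big(\theta(k,k;S_B)+\sum_{A\text{ a parent of }B}\vartheta(k;S_A,S_B)\Big),$$
$$\mathcal C_B=\big\{c\in\mathbb R^{X_1\cup X_2}:\ |c_i|\le C_2\kappa\omega_i,\ \ \|Uc\|_B\le\rho_B,\ \ \|\widehat{Uc}\|_\infty\le C_2\big\}.$$
Let $\Gamma_B=\max_{c\in\mathcal C_B}\langle g_B,Uc\rangle$, and let $b$ be $-K$ times a maximizer. Then $\langle g_B,Ub\rangle=-K\Gamma_B$.

Consider the residual of a single $u_i$. Changing from one reservoir of $B$ to another, with weight $S_B$, changes it by an element of $U\mathcal C_B$. So does changing the weight from that of a parent to $S_B$. This follows from (5) and Lemma 5.1(a),(c). We call such a change a *switch at $B$*. It has norm at most $\rho_B$, and its inner product with $g_B$ is at most $\Gamma_B$ in absolute value.

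**Step 4: rounding.** Form the two *base points* $\tau z^L+(1-\tau)z^R$, for $\tau=3/4$ and $\tau=1/4$, and add $b$ to their coefficients. On $X_1\cup X_2$ the coefficients are now
$$\tfrac14+b_i+c_i^1\qquad\text{and}\qquad\tfrac34+b_i+c_i^2,$$
where $|c^1_i|,|c^2_i|\le C_1\kappa\omega_i$.

Round $X_1$ first and then $X_2$, as follows. Halve with $\alpha_i=\frac12+2b_i$. An early vector ($\chi_i=1$) and a late vector ($\chi_i=0$) receive, respectively, the coefficient pairs
$$\big(\tfrac12+c_i^1/\alpha_i,\ 1\big)\qquad\text{and}\qquad\big(0,\ \tfrac12+c_i^2/(1-\alpha_i)\big).$$
The resulting errors at the two points are
$$\sum_i\delta_i\Big(\frac12+\frac{c_i^1}{\alpha_i}\Big)u_i\qquad\text{and}\qquad\sum_i\delta_i\Big(\frac12-\frac{c_i^2}{1-\alpha_i}\Big)u_i .$$
Call $e_0=\frac12\sum_i\delta_iu_i$ their *main part*.

Then halve the early and late sets, rounding the one remaining fractional coefficient of each vector. The vectors rounded to one form the earlier piece. Each of these halvings creates an error at only one point, and that error is its own main part.

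We replace every error by a residual, by subtracting the coefficients $\gamma_i$.

- Errors from $X_1$ use the reservoir $Y_B$. This changes $c^1$ and $c^2$ on $X_2$, before $X_2$ is rounded.
- Errors from $X_2$ are treated separately for the two states at each new point. From left to right, the four new states use the reservoirs made from the four pieces of $X_1$. The subtracted coefficients become their corrections.

In each halving, we use Lemma 3.2(c) to require $\langle g_B,w_B(e_0)\rangle\le0$. For $w_B(e_0)$, and for each residual $w$ that is actually used, we also require
$$\|\hat w\|_\infty\lesssim1,\qquad|\gamma_i|\lesssim\kappa\omega_i,\qquad\|w\|_B\le\rho_B/2 .$$
The first two are available by (5) and Lemma 3.2(a). The third is available by (1) and Lemma 5.1(b). Each residual used then differs from $w_B(e_0)$ by an element of $U\mathcal C_B$.

Consequently the bias and the rounding move each new state by a vector $h$ with
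$$\langle g_B,h\rangle\le-(K-O(1))\Gamma_B,\qquad\|h\|_B\lesssim K\rho_B,\qquad\|\hat h\|_\infty\lesssim K. \tag{12}$$

**Step 5: moving pins and updating $S$.** At each new state, change the coefficient of every pin to zero or one, according to its new block. Only pins that hit $B$ need a change, and each change has the form $\xi_u\tilde u$ with $\xi_u\in[0,1]$. Replace it by its residual in the reservoir $Y$ of that state.

Writing $w^Y=w(\,\cdot\,;Y,S_B)$, the new state is
$$\tau z^L+(1-\tau)z^R+h+\sum_u\xi_uw^Y(\tilde u). \tag{13}$$
Finally, replace each $S_r$ by $\max(S_r,\psi(y_r)/3)$.

The new corrections are $O(\kappa\omega_i)$, with a constant that does not depend on $C_1$. This fixes $C_1$ and then $C_2$. All rounding probabilities are $\frac12+O(K\kappa\omega_i)$, so (2) holds for small $\kappa$.

### 6.2 Potential Implies Low Discrepancy

**Lemma 6.1 (Bounded potential).** *The construction is defined at every level, and every state satisfies $\Phi\le2n$.*

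We first deduce the theorem from this lemma.

*Proof of Theorem 1.1.* By Lemma 4.2, at some level no free vectors remain. All corrections then vanish. Take one period of blocks and list their vectors block by block, in any order within a block.

A prefix of the $u_i$ that ends at a boundary is the difference of the positions of two states. By (10) and Lemma 6.1, each position has $\ell_q$-norm $O(\epsilon^{-1}n^{1/q})$. Each block holds $O(1)$ vectors by Lemma 4.1. Undoing the scaling, every prefix of the $v_i$ has $\ell_q$-norm
$$O\big(\eta^{-1/2}n^{\nu/2}\epsilon^{-1}n^{1/q}+1\big)=O(\epsilon^{-2}n^\epsilon).$$

For the lower bound, let $m$ be the largest power of two with $m\le n+1$. Delete the all-ones row from a normalized Hadamard matrix of order $m$. Its columns now sum to zero, and any $m/2$ of them have a sum of Euclidean norm $m/2$. After division by $(m-1)^{1/p}$, the columns have unit $\ell_p$-norm. The middle prefix of any order then has $\ell_q$-norm at least $(m-1)^\epsilon/2$. ∎

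### 6.3 Drift Analysis: Proof of Lemma 6.1

We use induction on the level. Assume that all states up to the current level have $\Phi\le2n$.

**Claim 6.2 (Locality).** *Let $\delta_0=K\sqrt\eta$. For each block $B$, the following agree coordinatewise up to a factor $1+O(\delta_0)$: the vector $S_B$, the $S$-parts of its states, the weights of its parents, and the $S$-parts of the states it produces.*

*Proof.* While $\psi(y_r)\le4S_r$, we have $|\psi'(y_r)|\lesssim S_r^{a/2}$. A displacement with $\|\hat h\|_\infty\lesssim K$ therefore changes $\psi(y_r)$ by
$$O(\delta_0S_r^{a/2-\nu})\le O(\delta_0S_r). \tag{14}$$
So each update in Step 5 multiplies $S_r$ by at most $1+O(\delta_0)$.

Call the difference between a new state and its base point a *displacement*. If $B'$ has one parent $B$, or two parents $B,B^+$, then, respectively,
$$\Delta_{B'}=\tfrac12\Delta_B+\text{displacements},\qquad\Delta_{B'}=\tfrac14(\Delta_B+\Delta_{B^+})+\text{displacements}. \tag{15}$$
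At most four displacements occur, with signs. They come from the parents and from the grandparent that created the common endpoint of $B$ and $B^+$.

By induction, (15) shows that the $S$-parts of neighboring states agree up to a factor $1+O(\delta_0)$. Each state of level $k'$ that enters the recursive definition of $S_B$ lies within $O(2^{-k'})$ of $B$. On the other hand, the $S$-part of a state of $B$ dominates a convex combination of the $S$-parts of nearby level-$k'$ states. The claim follows. ∎

For small $\eta$, we get $|S_B|^2\le4n$. So $S_B$ is a weight and the current level can be processed.

By (14), all points at which we evaluate $\Phi$ for a block $B$ lie in the convex region
$$\{(y,S):\ \psi(y_r)\le4S_r\text{ for all }r,\ \ S_B/2\le S\le2S_B\}.$$
There, the second derivatives of $H(\psi(y_r),S_r)$ in the variables $(y_r,y_r)$, $(y_r,S_r)$ and $(S_r,S_r)$ are $O(S_r^a)$, $O(S_r^{a/2})$ and $O(1)$, almost everywhere. Hence
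$$\Phi(z')\le\Phi(z)+\langle\nabla\Phi(z),z'-z\rangle+O(\|z'-z\|_B^2), \tag{16}$$
$$|\langle\nabla_y\Phi(z')-\nabla_y\Phi(z),h\rangle|\lesssim\|z'-z\|_B\|h\|_B. \tag{17}$$

Fix a newly produced state $z^*$, and let $\mathcal K$ be the cone of the block that produced it. Define
$$e_B=\rho_B^2+\sum_{u\in\mathcal P(B)\text{ hitting }B}p_B(u),\qquad\mathrm{cost}(B)=e_B+\|\Delta_B\|_B^2 .$$

**Claim 6.3 (Quadratic terms).** $\sum_{B\in\mathcal K}\mathrm{cost}(B)\lesssim_*\eta n/\epsilon^2$.

*Proof.* By Step 1, the weight of each block in $\mathcal K$ dominates the weights of all blocks of $\mathcal K$ at earlier levels. Let $S^*$ be the last weight. For any $u>0$, the function $L_r(uN_k,S)$ is nondecreasing in $k$ and in $S$. Along the cone it takes values in $[0,1+4\log S_r^*]$. Also,
$$\sum_r(S_r^*)^{2-\epsilon}(1+4\log S_r^*)\lesssim n/\epsilon. \tag{18}$$
Split the parent–child pairs of $\mathcal K$ into $O(1)$ families, each using disjoint pairs of levels. Telescoping shows that the $\vartheta$-terms sum to $O(n/\epsilon)$.

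By Lemma 5.1(b), each $p_B(u)$ in $e_B$ is $O_*(\eta\,\theta(k_0,k;S_A))$. Here $k_0$ is the level at which $u$ was pinned, and $A\in\mathcal K$ is the block attaining the maximum, of level $k$. By Lemma 4.1, these intervals $[k_0,k]$ cover each level $O(1)$ times. The same is true of the single-level intervals coming from the $\rho_B$. So we can split all the intervals into $O(1)$ families of disjoint intervals.

Now use the scalar inequality
$$\beta(\mu)\lesssim\sum_{j\in\mathbb Z}2^{-\epsilon|j|/12}\big(f(2^{j/2}\mu)-f(2^{(j-1)/2}\mu)\big).$$
It gives
$$\sum_{k'=k_0}^k\beta(\hat N_{k'})_{rr}\lesssim\sum_{j\in\mathbb Z}2^{-\epsilon|j|/12}\big(L_r(2^{j/2}N_{k+1},S_A)-L_r(2^{j/2}N_{k_0},S_A)\big).$$
Within a disjoint family, the differences for each fixed $j$ sum to at most $1+4\log S_r^*$. By (18) and $\sum_ks_k\lesssim n$, the $\theta$-terms sum to $O(n/\epsilon^2)$. Thus $\sum_{B\in\mathcal K}e_B\lesssim_*\eta n/\epsilon^2$.

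Finally, a displacement made by $B$ has squared norm $O_*(e_B)$. For its $y$-part this follows from (12), the definition of $p_B$, and Lemma 5.1(a),(b). Its $S$-part is controlled by its $y$-part, because $|\psi'|\lesssim S_r^{a/2}$. By (15) and Claim 6.2,
$$\|\Delta_{B'}\|_{B'}\le0.6\max_{B\text{ a parent of }B'}\|\Delta_B\|_B+O_*\Big(\sum_A\sqrt{e_A}\Big),$$
where $A$ ranges over the parents and grandparents of $B'$. The cone has at most two blocks per level, so $\sum\|\Delta_B\|_B^2\lesssim_*\sum e_B$. ∎

For a state $z$ of a block $B\in\mathcal K$, define the linearized potential
$$V(z)=\Phi(\zeta_B)+\langle\nabla\Phi(\zeta_B),z-\bar z_B\rangle-\sum_up_B(u)\lambda_u^2 .$$
At level $0$ this equals $n$. Set $V(z^*)=\Phi(z^*)$, and write $q_B(u)=\langle g_B,w_B(u)\rangle$.

Consider a state $z'$ produced by $B\in\mathcal K$ as in (13), and let $B'$ be the child to which it belongs. Assume that $B'\in\mathcal K$ or $z'=z^*$. Let $\lambda$ and $\lambda'$ be the maximizers in (11) for $B$ and $B'$, extended by zero to other pins. For $z'=z^*$, take $\lambda'=0$ and $\Gamma_{B'}=0$. Put
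$$\mu_u=\xi_u+\lambda'_u,\qquad Z(z')=\sum_{u\in\mathcal P(B)}p_B(u)(\mu_u-\lambda_u)^2 .$$
Let $\mathcal N(z')$ be the set of pins created at the level of $B$ for which $\mu_u>0$. There are $O(1)$ of them.

**Claim 6.4 (One step).** *We have*
$$V(z')\le\tau V(z^L)+(1-\tau)V(z^R)-\frac K2\Gamma_B-\frac12Z(z')+O(\Gamma_{B'})+O_*(\mathrm{cost}(B))+5\sum_{u\in\mathcal N(z')}q_B(\tilde u)_+ .$$
*Moreover, suppose $z'\ne z^*$, and $u$ is pinned between one and five levels after the level of $B$. Then*
$$|q_{B'}(u)-q_B(u)|\le O\big(\Gamma_B+\Gamma_{B'}+Z(z')/K\big)+O_*\big(\mathrm{cost}(B)+\mathrm{cost}(B')\big). \tag{19}$$

*Proof.* The residual $w^Y(\tilde u)$ differs from $w_{B'}(\tilde u)$ by two switches at $B'$. So convexity gives
$$V(z')\le\Phi\Big(z'+\sum_u\lambda'_uw^Y(\tilde u)\Big)-\sum_up_{B'}(u)\lambda_u'^2+O(\Gamma_{B'}).$$

We may undo the last update of $S$ without changing this value of $\Phi$. Indeed, an updated coordinate has $\psi(y_r)=3S_r$. By (14), it has $\psi\ge2S_r$ at the displayed point, where $H$ does not depend on its second argument.

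After this, the argument of $\Phi$ differs from $\zeta_B$ by
$$(\tfrac12-\tau)\Delta_B+h+\sum_u\mu_u\big(w^Y(\tilde u)-w_B(\tilde u)\big)+\sum_u(\mu_u-\lambda_u)w_B(\tilde u). \tag{20}$$
Its squared norm is $O_*(\mathrm{cost}(B))+O(Z(z')/K)$. Here we use $p_B(u)\ge K\|w_B(u)\|_B^2$ for pins in $\mathcal P(B)$, and Lemma 5.1(b) for new pins.

Apply (16) at $\zeta_B$, and consider the four linear terms in turn.

- The first, together with $\Phi(\zeta_B)$, equals $\tau V(z^L)+(1-\tau)V(z^R)+\sum_up_B(u)\lambda_u^2$.
- The second is bounded by (12).
- The third consists of switches at $B$, and contributes $O(\Gamma_B)$.
- In the fourth, a new pin contributes at most $5q_B(\tilde u)_+$.

It remains to treat $u\in\mathcal P(B)$. We have $\mu_u\in[0,r_B(u)]$, since $\xi_u=0$ unless $u$ hits $B$, and in that case $r_{B'}(u)\le r_B(u)-1$. Optimality in (11) therefore gives
$$(\mu_u-\lambda_u)\big(q_B(\tilde u)-2p_B(u)\lambda_u\big)\le0 .$$
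Also $p_{B'}(u)\ge p_B(u)$ whenever $\lambda_u'>0$. Hence
$$(\mu_u-\lambda_u)q_B(\tilde u)+p_B(u)\lambda_u^2-p_{B'}(u)\lambda_u'^2\le p_B(u)(\mu_u^2-\lambda_u'^2)-p_B(u)(\mu_u-\lambda_u)^2 .$$
The first term on the right vanishes unless $u$ hits $B$, and is then at most $16p_B(u)$. The second terms sum to $-Z(z')$. For large $K$, this proves the first assertion.

For (19), three switches reduce the difference to $\langle g_{B'}-g_B,w^Y(u)\rangle$. By (17), this is
$$O\big(\|\zeta_{B'}-\zeta_B\|_B^2+\|w^Y(u)\|_B^2\big).$$
Lemma 5.1(b) bounds the second term by $O_*(\rho_B^2)$. The vector $\zeta_{B'}-\zeta_B$ is the sum of (20), the update of $S$, the term $\pm\Delta_{B'}/2$, and bounded multiples of switches at $B'$. The bounds above give (19). ∎

*Proof of Lemma 6.1.* Walk backwards from $z^*$ to level $0$. From a state produced by $B$ as in (13), move to $z^L$ with probability $\tau$, and to $z^R$ otherwise. Each parent of a visited block is visited with conditional probability at least $1/4$. Summing Claim 6.4 along the walk gives, for large $K$,
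$$\Phi(z^*)\le n+O_*\Big(\sum_{B\in\mathcal K}\mathrm{cost}(B)\Big)+\mathbb E\sum_{\text{steps}}\Big(-\frac K4\Gamma_B-\frac12Z(z')+5\sum_{u\in\mathcal N(z')}q_B(\tilde u)_+\Big). \tag{21}$$

Fix a step whose block $B$ has level $k\ge5$, and a pin $u\in\mathcal N(z')$ with deciding block $A$. By the choice of direction, $q_A(\tilde u)\le0$.

We claim that the walk goes on to visit $A$ with conditional probability at least $1/16$. The pin hits $B$ or one of its descendants. So the center of $B$ is within $4.5\cdot2^{-k}$ of the center of the block that created the pin. In units of $2^{5-k}$, it is therefore within $3/4$ of the center of $A$. The block visited at level $k-3$ then has its center at distance less than one unit from that of $A$. Such a block is a grandchild of $A$, which proves the claim.

When the walk visits $A$, the quantity $q_B(\tilde u)_+$ is at most the sum of the left sides of (19) over the next five steps. So it is at most 16 times the conditional expectation of that sum. If $k<5$, the same bound holds using the remaining steps, because $g_A=0$ for every block $A$ of level $0$.

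Each step is charged in this way by $O(1)$ pins. By (19), the last term in (21) therefore contributes at most
$$O\Big(\mathbb E\sum_{\text{steps}}\big(\Gamma_B+Z(z')/K\big)\Big)+O_*\Big(\sum_{B\in\mathcal K}\mathrm{cost}(B)\Big).$$
For large $K$, the first part is absorbed by the negative terms of (21). Claim 6.3 now gives
$$\Phi(z^*)\le n+O_*(\eta n/\epsilon^2)\le2n,$$
provided $c_1$ is small enough. This completes the induction. ∎

## References

[Ade26] I. Aden-Ali. Optimal online discrepancy minimization in linear time. arXiv:2607.04388, 2026.

[ALS21] R. Alweiss, Y. P. Liu, and M. Sawhney. Discrepancy minimization via a self-balancing walk. STOC, 2021.

[AT26] D. J. Altschuler and K. Tikhomirov. Online Beck–Fiala down to logarithmic sparsity. arXiv:2607.14238, 2026.

[Ban12] W. Banaszczyk. On series of signed vectors and their rearrangements. *Random Structures & Algorithms* 40, 2012.

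[Bár08] I. Bárány. On the power of linear dependencies. In *Building Bridges*, 2008.

[BDGL18] N. Bansal, D. Dadush, S. Garg, and S. Lovett. The Gram–Schmidt walk: a cure for the Banaszczyk blues. STOC, 2018.

[BJMSS21] N. Bansal, H. Jiang, R. Meka, S. Singla, and M. Sinha. Online discrepancy minimization for stochastic arrivals. SODA, 2021.

[Cha74] G. M. Chaikin. An algorithm for high-speed curve generation. *Computer Graphics and Image Processing* 3, 1974.

[DJJ26] K. Dutta, A. V. Jha, and H. Jiang. Near-optimal constructive bounds for $\ell_2$ prefix discrepancy and Steinitz problems via affine spectral independence. arXiv:2604.13355, 2026.

[GFL26] S. Guo, E. X. Fang, and J. Lu. Vector balancing via directional total variation. arXiv:2609.11189, 2026.

[GS80] V. S. Grinberg and S. V. Sevastyanov. Value of the Steinitz constant. *Functional Analysis and Its Applications* 14, 1980.

[HSSZ24] C. Harshaw, F. Sävje, D. A. Spielman, and P. Zhang. Balancing covariates in randomized experiments with the Gram–Schmidt walk design. *Journal of the American Statistical Association* 119, 2024.

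[Kin26] S. Kintali. On the fixed-order strong Komlós conjecture. Preprint, 2026.

[KL26] S. R. Karingula and S. Lovett. An elementary proof of the Komlós conjecture. arXiv:2609.20979, 2026.

[KRR24] J. Kulkarni, V. Reis, and T. Rothvoss. Optimal online discrepancy minimization. STOC, 2024.

[Lew78] D. R. Lewis. Finite dimensional subspaces of $L_p$. *Studia Mathematica* 63, 1978.

[LSV86] L. Lovász, J. Spencer, and K. Vesztergombi. Discrepancy of set-systems and matrices. *European Journal of Combinatorics* 7, 1986.

[Ope26] OpenAI. The Euclidean Steinitz–Bergström theorem. Preprint, github.com/openai/math, 2026.

[RR23] V. Reis and T. Rothvoss. Vector balancing in Lebesgue spaces. *Random Structures & Algorithms* 62, 2023.

[Ste13] E. Steinitz. Bedingt konvergente Reihen und konvexe Systeme. *Journal für die reine und angewandte Mathematik* 143, 1913.
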